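\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Reg}{R}
\DeclareMathOperator{\LC}{H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
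\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\eps}{\varepsilon}

\title{Finiteness of non-commutative crepant resolutions of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Gorenstein singularity of characteristic zero has only finitely many non-commutative crepant resolutions of each rank.
\end{abstract}

\maketitle

\section{Introduction}

Fix a normal local domain $R$ which is Gorenstein. Van den Bergh introduced the following notion in \cite{V1}.

\begin{dfn}
A non-zero reflexive $R$-module $M$ gives a \emph{non-commutative crepant resolution} (NCCR) of $R$ if the algebra $A=\End_R(M)$
\begin{enumerate}
\item is maximal Cohen--Macaulay (MCM) over $R$, and
\item has finite global dimension.
\end{enumerate}
We refer to the rank of $M$ as the rank of the NCCR.
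\end{dfn}

A complex variety has only finitely many projective crepant resolutions (\cite{BCHM}). There are two reasons why the set of modules giving NCCRs is often infinite. One can \emph{twist} $M$, that is, replace it by $(M\otimes_RL)^{**}$ with $L$ reflexive of rank one, and this does not change $A$. Also, the rank can be unbounded even if $M$ has no repeated summands (\cite{IY}). The finiteness problem asks whether these are the only reasons.

For a few classes of threefolds the NCCRs have been classified, notably compound Du Val singularities (\cite{We}) and anticanonical cones over del Pezzo surfaces (\cite{NV}). The closest general result that we know is due to Dao and Shipman (\cite{DS}). They proved that a graded isolated singularity has, up to shifts, finitely many indecomposable MCM modules $M$ of each multiplicity with $\Ext^1_R(M,M)=0$, and they raised the question of such finiteness over other local rings. Their theorem applies to NCCRs when $R$ is a graded isolated singularity of dimension at least three and $M$ is MCM. In general, a module giving an NCCR need not be MCM, and it need not have $\Ext^1_R(M,M)=0$.

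Here we solve the finiteness problem for NCCRs in characteristic zero. There is no assumption on the dimension, the singular locus or the depth of $M$, and no grading is needed.

\begin{thm}\label{main}
Let $R$ be an excellent Gorenstein normal local domain containing a field. Assume one of the following:
\begin{enumerate}
\item $R$ has characteristic zero.
\item $R$ is regular in codimension $2$ and has perfect residue field.
\end{enumerate}
Then for each $r$ there are, up to isomorphism and twisting, only finitely many modules of rank $r$ which give an NCCR of $R$. In particular, the NCCRs of rank $r$ fall into finitely many isomorphism classes of $R$-algebras.
\end{thm}

The paper is arranged as follows. In Section \ref{deform} we parametrize the algebras $A$ rather than the modules $M$. The reason is that $A$ is free over a Noether normalization, whereas the number of generators of $M$ is not bounded in terms of its rank. When $R$ is regular in codimension $2$, the depth of $A$ rules out first order deformations of $A$.

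Section \ref{codim2} treats singularities in codimension $2$. There $A$ can have first order deformations, even for the $A_1$ surface singularity. We control them with a derivation of $R$ which lifts to every algebra under consideration, but to no non-trivial first order deformation.

In Section \ref{finite} we prove a finiteness theorem for MCM algebras which are Azumaya in codimension $1$ (Theorem \ref{algebras}). It requires neither finite global dimension nor the Gorenstein property, and it covers the twisted NCCRs of \cite{V2}. We deduce Theorem \ref{main}, show that NCCRs of a graded singularity can be graded, and give examples concerning the hypotheses.

The principle that rigid objects have open orbits, and hence are finite in number, is classical; see \cite{DS} and \cite{Eis} for MCM modules and lattices. We use the Artin--Rees lemma in the manner of \cite{Ei}. We do not treat mixed characteristic, or singularities in codimension $2$ in positive characteristic, and we make no claim about arbitrary rigid modules.

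\section{Depth and deformations of NCCRs}\label{deform}

Until Theorem \ref{algebras}, $R$ is a complete Cohen--Macaulay normal local domain of dimension $d$ containing its residue field $k$, which is algebraically closed and uncountable. We write $\Omega$ for the module of finite (continuous) differentials of $R$ over $k$. Condition $(\Reg_2)$ means regularity in codimension $2$.

\begin{dfn}
A module-finite $R$-algebra $A$ is \emph{admissible} if it is MCM, $A_\fq$ is an Azumaya $R_\fq$-algebra for every prime $\fq$ of height at most $1$, and $R\to A$ has an $R$-linear retraction.
\end{dfn}

In characteristic zero the last condition follows from the others, by the reduced trace.

Let $J$ be the ideal of all $a\in R$ such that, for every MCM module $N$, multiplication by $a$ on $N$ factors through a finite free module. Put $U=\Spec R\setminus V(J)$. The following fact is well known.

\begin{lem}\label{different}
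$U$ contains the regular locus of $R$. In particular $J$ has height at least $2$.
\end{lem}

\begin{proof}
Suppose $R_\fq$ is regular. By the Jacobian criterion, $\Omega_\fq$ is generated by $d$ elements. So $d$ general $k$-linear combinations of generators of the maximal ideal give a Noether normalization $P\subset R$ with $(\Omega_{R/P})_\fq=0$. By Nakayama's Lemma there is an $e\in R\otimes_PR$ which kills the kernel of $R\otimes_PR\to R$ and whose image $a\in R$ is not in $\fq$. An MCM module $N$ is free over $P$. The map $y\mapsto e(1\otimes y)$ from $N$ to the free $R$-module $R\otimes_PN$ is $R$-linear, and its composite with $R\otimes_PN\to N$ is $a$.
\end{proof}

Fix generators $a_1,\dots,a_s$ of $J$. They allow us to express admissibility by equations which do not depend on the algebra.

\begin{lem}\label{sandwich}
Let $A$ be an MCM $R$-algebra with a retraction $\rho:A\to R$. Then $A$ is admissible if and only if for each $j$ there are finitely many elements $u_l,v_l\in A$ with
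\begin{equation}\label{eqsand}
\sum_l u_l\,y\,v_l=a_j\rho(y)\qquad\text{for all } y\in A.
\end{equation}
In this case $A$ is Azumaya over $U$.
\end{lem}

\begin{proof}
Let $A$ be admissible. The natural map $A\otimes_RA^{\mathrm{op}}\to\End_R(A)$ is bijective in codimension $1$, so it identifies its target with the double dual of its source. Multiplication by $a_j$ on the source factors through a finite sum of copies of $A$, which is reflexive. Hence $a_j$ kills the cokernel, and $a_j\rho$ lies in the image.

Conversely, assume \eqref{eqsand} and invert $a_j$. Taking $y=1$ gives $\sum a_j^{-1}u_lv_l=1$, and taking $y$ central shows that the center is $R[a_j^{-1}]$. By a theorem of Braun (\cite{Br}), a ring is Azumaya over its center if it has elements $u'_l,v_l$ with $\sum u'_lv_l=1$ such that $\sum u'_lyv_l$ is central for all $y$. So $A$ is Azumaya over $U$, and Lemma \ref{different} finishes the proof.
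\end{proof}

\begin{construct}\label{cons}
Fix a Noether normalization $S=k[[x_1,\dots,x_d]]\subset R$, with maximal ideal $\fm$, and an $S$-basis of $R$. Fix $r\geq1$ and let $V$ be the free $S$-module with basis $b_1,\dots,b_h$, where $h=r^2\rank_SR$. Put
$$C^0=\End_S(V),\qquad C^1=\Hom_S(V\otimes_SV,V)\oplus\Hom_S(R,V).$$
For $w=(\mu,\eta)\in C^1$, let $F(w)$ be the list of $S$-multilinear maps
\begin{gather*}
\mu(\mu(a,b),c)-\mu(a,\mu(b,c)),\qquad \mu(\eta f,\eta f')-\eta(ff'),\\
\mu(\eta f,a)-\mu(a,\eta f),\qquad \mu(\eta 1,a)-a,
\end{gather*}
where $a,b,c\in V$ and $f,f'\in R$. Then $F$ is a polynomial map from $C^1$ to a finite free $S$-module $C^2$, and it is equivariant for $G=\GL_S(V)$. The $G$-orbits of zeros of $F$ are the isomorphism classes of MCM $R$-algebras of rank $r^2$. We call $w$ admissible if $F(w)=0$ and the corresponding algebra $A$ is admissible.

For such a $w$ we have a complex
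$$C^0\xrightarrow{\ d^0\ }C^1\xrightarrow{\ d^1\ }C^2,$$
where $d^0(g)=g\cdot w$ is the Lie algebra action and $d^1$ is the derivative of $F$ at $w$. The complex is $R$-linear if we let $R$ act on the values of the cochains. Let $T=T(w)$ be its middle cohomology, a finite $R$-module. A cocycle $z$ defines an algebra $A_z$ over $R[\eps]=R\otimes_kk[\eps]/(\eps^2)$, with structure constants $w+\eps z$. This deformation of $A$ is trivial exactly when $z$ is a coboundary.
\end{construct}

The next lemma is the counterpart for algebras of the fact that the depth of $\Hom_R(M,M)$ forces $\Ext^1_R(M,M)$ to vanish; compare \cite[Lemma 2.3]{Da}.

\begin{lem}\label{depth}
Let $w$ be admissible and let $\fg=\Der_R(A)$.
\begin{enumerate}
\item The map $\ad:A/R\to\fg$ is bijective.
\item $T$ is an $R$-submodule of $\LC^1(U,\fg)=\LC^2_J(\fg)$.
\item Every associated prime of $T$ contains $J$ and has height $2$. In particular, $T=0$ if $R$ is $(\Reg_2)$.
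\end{enumerate}
\end{lem}

\begin{proof}
The module $A/R$ is a summand of $A$, so it is MCM or zero. The map in (1) is bijective over $U$, where $A$ is Azumaya, and both sides are reflexive.

An Azumaya algebra is projective and separable, so $A_z$ is trivial over each member of an affine cover of $U$. The trivializations differ by automorphisms $1+\eps g_{\alpha\beta}$, where $(g_{\alpha\beta})$ is a \v Cech cocycle with values in $\fg$. This defines an $R$-linear map $T\to\LC^1(U,\fg)$. If the class of $(g_{\alpha\beta})$ vanishes, then $A_z$ is trivial over $U$. The trivialization extends to $\Spec R$, because $A_z$ and $A[\eps]$ are MCM $R$-modules. This proves (2).

Finally, $\Hom_R(R/J,\LC^2_J(\fg))=\Ext^2_R(R/J,\fg)$. This is zero if $J$ has height at least $3$. Otherwise it embeds in $\fg/(a,a')\fg$ for a regular sequence $a,a'$ in $J$, and all associated primes of the latter module have height $2$.
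\end{proof}

\begin{eg}\label{A1}
Without $(\Reg_2)$ the module $T$ can be non-zero, even for an NCCR. Let $Q=k[[x,y,z,\lambda]]/(xy-z^2+\lambda^2)$ and $R=Q/(\lambda)$, so that $Q/(\lambda^2)=R[\eps]$. The reduction of $\End_Q(Q\oplus(x,z+\lambda))$ modulo $\lambda^2$ is a deformation of the NCCR $\End_R(R\oplus(x,z))$. It is free as an $R$-module, so it is not trivial.
\end{eg}

\section{Singularities in codimension two}\label{codim2}

\begin{dfn}
We say that $R$ satisfies $(\mathrm Q)$ if it has characteristic zero and, for each prime $\fp$ of height $2$, the completed strict henselization of $R_\fp$ has the form $K[[u,v]]^\Gamma$ for a field $K$ and a finite group $\Gamma\subset\GL_2(K)$.
\end{dfn}

For example, log terminal singularities satisfy $(\mathrm Q)$. We assume $(\mathrm Q)$ in this section. Let $\mathcal P$ be the finite set of height $2$ primes containing $J$, and let $\fa$ be their intersection. For $\fp\in\mathcal P$ we write $B=\widetilde B^\Gamma$ for the completed strict henselization, with $\widetilde B=K[[u,v]]$ and $\fn=(u,v)$. We may assume that $\Gamma$ contains no pseudo-reflections, so that $\widetilde B$ is \'etale over $B$ away from $\fn$.

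Every derivation $\xi:R\to B$ extends uniquely to $B$, and then to $\widetilde B$, where it commutes with $\Gamma$. Suppose that $\xi(R)\subset\fp B$. Then $\xi(B)\subset\fp B$, so $\xi$ preserves $\fp\widetilde B$ and, the characteristic being zero, its radical $\fn$. Hence $\xi(\widetilde B)\subset\fn$, and $\xi$ induces a $K$-linear endomorphism of $\fn/\fn^2$. We call it the \emph{linear part} of $\xi$ at $\fp$. It depends $B$-linearly on $\xi$.

\begin{lem}\label{euler}
There is a $k$-derivation $\xi$ of $R$ with $\xi(R)\subset\fa$ such that, at each $\fp\in\mathcal P$, the eigenvalues $\alpha,\beta$ of its linear part satisfy $i\alpha+j\beta\neq0$ for all integers $i,j\geq1$.
\end{lem}

\begin{proof}
Let $\xi_1,\dots,\xi_m$ generate $\Hom_R(\Omega,\fa)$, and fix $\fp\in\mathcal P$. Lift a system of parameters of $R/\fp$ to obtain a subring $P=k[[t_1,\dots,t_{d-2}]]$ of $R$. We may take the coefficient field $K$ to be the algebraic closure in $B$ of the fraction field of $P$, and choose $u,v$ so that $\Gamma$ acts linearly.

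The Euler derivation $\theta=u\partial_u+v\partial_v$ maps $B$ into $\fp B$, so it induces $P$-linear derivations $R/\fp^n\to B/\fp^nB$. These factor through $\Omega$, since $R/\fp^n$ is finite over $P$. Passing to the limit, we get
$$\theta\in\Hom_R(\Omega,\fp B)=\Hom_R(\Omega,\fa)\otimes_RB.$$
Thus the identity is a $K$-linear combination of the linear parts of the $\xi_l$. For the linear part of $\sum c_l\xi_l$, the quantity
$$(i\alpha+j\beta)(j\alpha+i\beta)=ij(\alpha+\beta)^2+(i-j)^2\alpha\beta$$
is therefore a non-zero polynomial in the $c_l$. As $k$ is uncountable, some point of $k^m$ is a zero of none of these polynomials, for any $i$, $j$ and $\fp$.
\end{proof}

We fix such a $\xi$. It need not preserve $S$, so we must say what it means, in terms of structure constants, for $\xi$ to lift to an algebra.

\begin{construct}\label{twist}
Let $w=(\mu,\eta)$ be a zero of $F$, with algebra $A$, and let $\eps'$ be a second variable of square zero. Write $A^\xi$ for the ring $A[\eps']$ with the structure map $\eta+\eps'\eta\xi$. Define $\partial:V\to V$ by
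$$\partial\Big(\sum s_lb_l\Big)=\sum\mu(\eta\xi(s_l),b_l).$$
Then $1+\eps'\partial:V[\eps']\to A^\xi$ is an isomorphism of $S[\eps']$-modules. It gives $A^\xi$ the structure constants $w+\eps'\Phi(w)$, where
$$\Phi(w)=\big(\mu(\partial-,-)+\mu(-,\partial-)-\partial\mu,\ \ \eta\xi-\partial\eta\big).$$
In the chosen bases, the entries of $\Phi(w)$ are fixed polynomials over $S$ in the entries of $w$ and their first partial derivatives. We use these polynomials to define $\Phi$ on all of $C^1$, and we write $\Phi'_w$ for its linearization at $w$.

For $\gamma\in C^0$, the map $\nabla=\partial+\gamma$ is a derivation of $A$ extending $\xi$ if and only if
\begin{equation}\label{lift}
\Phi(w)=\gamma\cdot w,
\end{equation}
and every such derivation arises in this way. Given a solution $\gamma$, we put
$$L_\gamma(z)=\Phi'_w(z)-\gamma\cdot z\qquad(z\in C^1).$$
\end{construct}

\begin{lem}\label{lie}
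Let $w$ be admissible and let $\gamma$ solve \eqref{lift}. The operator $\mathcal L$ on $\LC^1(U,\fg)$ induced by $g\mapsto[\nabla,g]$ preserves $T$, and its restriction to $T$ does not depend on $\gamma$. If $z$ is a cocycle, then so is $L_\gamma(z)$, and its class is $-\mathcal L[z]$.
\end{lem}

\begin{proof}
Apply Construction \ref{twist} to $A_z$, over $k[\eps]$. After acting by $1-\eps'\gamma$, the structure constants of $(A_z)^\xi$ become
$$w+\eps\big(z+\eps'L_\gamma(z)\big).$$
So $L_\gamma(z)$ is a cocycle. Moreover, once $A[\eps']$ is identified with $A^\xi$ by $1+\eps'\nabla$, the algebra $(A_z)^\xi$ is the deformation of $A[\eps']$ with class $[z]+\eps'[L_\gamma(z)]$. On the other hand, if $A_z$ is glued over $U$ by the maps $1+\eps g_{\alpha\beta}$, then this deformation is glued by
$$(1-\eps'\nabla)(1+\eps g_{\alpha\beta})(1+\eps'\nabla)=1+\eps\big(g_{\alpha\beta}-\eps'[\nabla,g_{\alpha\beta}]\big).$$
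This gives the formula, and shows that $\mathcal L(T)\subset T$.

By Lemma \ref{depth}(1), two choices of $\nabla$ differ by $\ad(a)$ with $a\in A$. Since $a$ lifts to $A_z$, the $A$-valued cocycle $(g_{\alpha\beta}(a))$ is a coboundary. Hence so is $[g_{\alpha\beta},\ad a]=\ad(g_{\alpha\beta}(a))$. Thus $\ad(a)$ acts as zero on $T$.
\end{proof}

\begin{prop}\label{estimate}
Let $w$ be admissible.
\begin{enumerate}
\item The derivation $\xi$ lifts to $A$, that is, \eqref{lift} has a solution.
\item There is a constant $c$ such that, for $t\in T$ and $n\geq0$, the condition $\mathcal L(t)\in\fm^{n+c}T$ implies $t\in\fm^nT$. In particular, $\mathcal L$ is injective on $T$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\fp\in\mathcal P$. The reflexive hull of $A\otimes_R\widetilde B$ is free, and Azumaya in codimension $1$. It is therefore Azumaya, and isomorphic to the matrix ring $M_r(\widetilde B)$. Its ring of $\Gamma$-invariants is $A\otimes_RB$. The action of $\Gamma$ is given by a cocycle with values in $\PGL_r(\widetilde B)$. Averaging modulo the successive powers of $\fn$ turns this cocycle into a homomorphism $\Gamma\to\PGL_r(K)$. After conjugation it takes values in $\PGL_r(\overline{\mathbb Q})$. So applying $\xi$ to the entries of a matrix commutes with $\Gamma$, and gives a derivation $\nabla_0$ of $A\otimes_RB$ extending $\xi$.

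The class of the cocycle $\Phi(w)$ in $T\subset\LC^1(U,\fg)$ is represented by the differences of local lifts of $\xi$. Because $\nabla_0$ exists, this class vanishes after the flat base change to $B$, and hence in $T_\fp$. This holds for all $\fp\in\mathcal P$, so the class is zero by Lemma \ref{depth}(3). This proves (1).

Next we show that $\mathcal L$ is injective on $T_\fp$. A global lift $\nabla$ differs from $\nabla_0$ by an inner derivation of $A\otimes_RB$, and these act as zero on $T\otimes_RB$ by the proof of Lemma \ref{lie}. We have
$$T\otimes_RB\subset\LC^2_\fn\big(\mathfrak{sl}_r(\widetilde B)\big),$$
so it suffices to see that $\xi$ is injective on $\LC^2_\fn(\widetilde B)$. Filter this module by the annihilators of the powers of $\fn$. Each graded piece has as a basis the monomials $u^{-i}v^{-j}$ with $i,j\geq1$ and $i+j$ fixed. On it, $\xi$ acts $K$-linearly with eigenvalues $-(i\alpha+j\beta)$. These are non-zero by Lemma \ref{euler}.

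The submodules $T_j=(0:_T\fa^j)$ form a finite filtration of $T$. Since
$$\mathcal L(ft)=f\mathcal L(t)+\xi(f)t\qquad\text{and}\qquad\xi(R)\subset\fa,$$
the operator $\mathcal L$ preserves each $T_j$ and is $R$-linear on $T_j/T_{j-1}$. The localizations $(T_j/T_{j-1})_\fp$ are finite dimensional over the residue field of $\fp$. By injectivity on $T_\fp$ and induction on $j$, the operator $\mathcal L$ is bijective on each of them. The module $T_j/T_{j-1}$ embeds in $\Hom_R(\fa^{j-1},T)$, so its associated primes lie in $\mathcal P$. Thus $\mathcal L$ is injective on $T_j/T_{j-1}$.

We now prove (2) for $T_j$ in place of $T$, by induction on $j$. Suppose $t\in T_j$ and $\mathcal L(t)\in\fm^nT_j$. The Artin--Rees lemma, applied to the injective linear map on $T_j/T_{j-1}$, gives $t=t'+t''$ with $t'\in T_{j-1}$ and $t''\in\fm^{n-c_1}T_j$. Then
$$\mathcal L(t')\in T_{j-1}\cap\fm^{n-c_1-1}T_j\subset\fm^{n-c_2}T_{j-1}.$$
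Here $c_1$ and $c_2$ are independent of $t$ and $n$. The induction hypothesis applies to $t'$.
\end{proof}

\section{Finiteness of non-commutative crepant resolutions}\label{finite}

Assume now that $R$ satisfies $(\Reg_2)$ or $(\mathrm Q)$. We first show that, among admissible algebras, each one is determined by a finite jet of its structure constants.

\begin{prop}\label{newton}
Let $w$ be admissible. There is a constant $c$ with the following property. Let $n>2c$, let $w'\equiv w\pmod{\fm^n}$, and assume one of the following:
\begin{enumerate}
\item $R$ is $(\Reg_2)$ and $F(w')\equiv0\pmod{\fm^{2n}}$.
\item $R$ satisfies $(\mathrm Q)$ and $w'$ is admissible.
\end{enumerate}
Then there is a $\sigma\in G$ with $\sigma\equiv1\pmod{\fm^{n-c}}$ and $\sigma w'\equiv w\pmod{\fm^{2n-2c}}$. If moreover $F(w')=0$, then $w'\in Gw$.
\end{prop}

\begin{proof}
The constants $c_i$ below depend only on $w$, and we may assume that $n$ exceeds them. Put $\delta=w'-w$. Then $d^1\delta\in\fm^{2n}C^2$, so by the Artin--Rees lemma there is a cocycle $z$ with $\delta\equiv z\pmod{\fm^{2n-c_1}}$. We claim that
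\begin{equation}\label{claim}
\delta\in\im d^0+\fm^{2n-c_2}C^1.
\end{equation}
In case (1) this holds because $T=0$.

In case (2), Proposition \ref{estimate}(1) gives a $\gamma'$ with $\Phi(w')=\gamma'\cdot w'$. It also shows that $\Phi(w)-\gamma'\cdot w$ lies in $\im d^0$. This element belongs to $\fm^{n-1}C^1$, so it equals $\gamma''\cdot w$ for some $\gamma''\in\fm^{n-c_3}C^0$. Then $\gamma=\gamma'+\gamma''$ solves \eqref{lift}, and
$$\Phi(w')-\Phi(w)=\gamma\cdot\delta-\gamma''\cdot w-\gamma''\cdot\delta.$$
The left side is congruent to $\Phi'_w(\delta)$ modulo $\fm^{2n-2}$. Since $L_\gamma$ lowers the $\fm$-adic order by at most $1$, we obtain
$$L_\gamma(z)\in\im d^0+\fm^{2n-c_4}C^1.$$
By Lemma \ref{lie} and the Artin--Rees lemma for $T\subset C^1/\im d^0$, we have $\mathcal L[z]\in\fm^{2n-c_5}T$. The operator $\mathcal L$ does not depend on $\gamma$, so \eqref{claim} follows from Proposition \ref{estimate}(2).

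One more use of the Artin--Rees lemma gives a constant $c$ and a $g\in\fm^{n-c}C^0$ with $\delta\equiv g\cdot w\pmod{\fm^{2n-c}}$. Take $\sigma=1-g$. If $F(w')=0$, then we can repeat this step, because $2n-2c>n$. The product of the successive $\sigma$ converges in $G$ and takes $w'$ to $w$.
\end{proof}

Let $k_0\subset k$ be a countable algebraically closed subfield such that the coefficients of $F$, and under $(\mathrm Q)$ those of $\Phi$, lie in $k_0[[x_1,\dots,x_d]]$. Write $w_n$ for the image of $w$ in the affine space $C^1/\fm^nC^1$. The connected algebraic group $G_n=\GL_h(S/\fm^n)$ acts on this space, and the action is defined over $k_0$.

\begin{prop}\label{countable}
Let $w$ be admissible and $n>2c$, with $c$ as in Proposition \ref{newton}. Then the orbit $G_nw_n$ contains a $k_0$-point.
\end{prop}

\begin{proof}
Let $Y_0$ be the smallest closed $k_0$-subvariety containing $w_n$, and let $Y$ be the closure of $G_nY_0$. It is irreducible and $G_n$-stable. Replace $w$ by $\sigma w$, where the image of $\sigma$ in $G_n$ is generic over $k_0(w_n)$. This does not affect $c$, and makes $w_n$ a generic point of $Y$ over $k_0$.

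Put $\kappa=k_0(w_n)$. As $D$ runs through $\Der_{k_0}(\kappa,k)$, the vectors $Dw_n$ form a space of dimension $\dim Y$. We shall show that they lie in $C^0\cdot w_n$. The orbit then has dimension $\dim Y$, so it is open in $Y$ and contains a $k_0$-point.

Under $(\mathrm Q)$ the characteristic is zero, so $D$ extends to $k$. Apply it to the Taylor coefficients in the equations $F(w)=0$ and $\Phi(w)=\gamma\cdot w$. We find that $Dw$ is a cocycle and that $L_\gamma(Dw)=(D\gamma)\cdot w$. Since $\mathcal L$ is injective, $Dw$ is a coboundary, as required.

Under $(\Reg_2)$, it suffices to find a zero $\widetilde w$ of $F$ with Taylor coefficients in $\kappa$ and $\widetilde w_n=w_n$. Indeed, $\widetilde w\in Gw$ by Proposition \ref{newton}, and the cocycle $D\widetilde w$ is a coboundary because $T(\widetilde w)=0$. We construct $\widetilde w$ by successive approximation, starting with the truncation of $w$ modulo $\fm^n$. Suppose that $w'$ has coefficients in $\kappa$ and is congruent modulo $\fm^l$, with $l\geq n$, to a point of $Gw$. The linear system
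$$F(w')+F'_{w'}(\delta)\equiv0\pmod{\fm^{2l}},\qquad\delta\in\fm^lC^1,$$
has a solution over $k$, and hence one over $\kappa$. For this solution, $F(w'+\delta)\equiv0\pmod{\fm^{2l}}$. By Proposition \ref{newton}(1), $w'+\delta$ is congruent to a point of $Gw$ modulo $\fm^{2l-2c}$. The process converges to the desired $\widetilde w$.
\end{proof}

\begin{thm}\label{algebras}
Let $R$ be a complete normal local domain containing its residue field $k$, which is algebraically closed. If $R$ satisfies $(\Reg_2)$ or $(\mathrm Q)$, then there are only finitely many isomorphism classes of admissible $R$-algebras of each rank.
\end{thm}

\begin{proof}
If an admissible algebra exists, then its summand $R$ is Cohen--Macaulay. Assume first that $k$ is uncountable. By Propositions \ref{newton} and \ref{countable}, every $G$-orbit of admissible points has the form
$$\{w\ \text{admissible}\mid w_n\in G_np\}$$
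for an integer $n$ and a $k_0$-point $p$. So there are only countably many such orbits. Suppose there are infinitely many, and list them as $(n_i,p_i)$ for $i\geq1$.

Take as unknowns the Taylor coefficients of a point $w\in C^1$, of a map $\rho\in\Hom_S(V,R)$, and of $s$ tensors in $V\otimes_SV$. Impose the following conditions:
\begin{itemize}
\item $F(w)=0$, and $\rho$ is an $R$-linear retraction;
\item the $j$-th tensor satisfies \eqref{eqsand}, for $1\leq j\leq s$;
\item $w_{n_i}\notin G_{n_i}p_i$ for all $i$.
\end{itemize}
These are countably many constructible conditions, each in finitely many unknowns. By Lemma \ref{sandwich}, any finite number of them have a common solution, coming from an orbit far enough down the list. Hence they all have a common solution in an ultrapower of $k$. That solution generates a countable extension of the countable field over which the conditions are defined, and this extension embeds in $k$ over that field. So there is a solution in $k$. By Lemma \ref{sandwich} it gives an admissible point which lies in none of the orbits, a contradiction.

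If $k$ is countable, choose an uncountable algebraically closed $k'\supset k$. The map $R\to R\otimes_Sk'[[x_1,\dots,x_d]]$ is regular, so it preserves normality, $(\Reg_2)$, $(\mathrm Q)$ and admissibility. Suppose that $w$ and $w'$ become conjugate over $k'$. Then the sets $\{\sigma\in G_n(k)\mid\sigma w_n=w'_n\}$ are non-empty by the Nullstellensatz. They are cosets of algebraic subgroups, so they satisfy the Mittag-Leffler condition and have non-empty inverse limit. Thus $w$ and $w'$ are conjugate over $k$.
\end{proof}

\begin{lem}\label{kleinian}
Let $R$ be a complete Gorenstein normal local domain containing $\mathbb Q$. If $R$ has an admissible algebra $A$ of finite global dimension, then $R$ satisfies $(\mathrm Q)$.
\end{lem}

\begin{proof}
Let $B$ be the completed strict henselization at a prime of height $2$. The algebra $A_B=A\otimes_RB$ has finite global dimension, because the residue field extension is separable. It is MCM, and the reduced trace identifies it with its $B$-dual. It follows that $A_B$-modules which are MCM over $B$ are projective (see \cite[Lemma 4.2]{V1}). An MCM $B$-module $N$ is a $B$-summand of such a module, namely $\Hom_B(A_B,N)$. So $N$ is a summand of a sum of copies of $A_B$, and $B$ has finite Cohen--Macaulay type. A complete Gorenstein surface singularity of finite Cohen--Macaulay type over an algebraically closed field of characteristic zero is Kleinian (see \cite[Chapters 6 and 9]{LW}).
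\end{proof}

In particular, a complete Gorenstein singularity over an algebraically closed field of characteristic zero has finitely many twisted NCCRs of each rank. We can now prove the main result.

\begin{proof}[Proof of Theorem \ref{main}]
Let $R'$ be obtained from the completion of $R$ by a completed extension of a coefficient field to its algebraic closure. The map $R\to R'$ is regular, so $R'$ is a Gorenstein normal domain, which is $(\Reg_2)$ in case (2). Let $M$ give an NCCR of $R$. The residue field of $R$ is perfect, so $M'=M\otimes_RR'$ gives an NCCR $A'$ of $R'$.

Let $L$ be a reflexive $R'$-module of rank one. A finite projective resolution of the $A'$-module $\Hom_{R'}(M',L)$ comes from a complex
$$0\to M_t\to\dots\to M_0\to L\to0$$
with $M_i\in\add M'$, and this complex is exact in codimension $1$. Taking determinants shows that $\Cl(R')$ is finitely generated (compare \cite{DITV}). Taking ranks shows that some summand of $M'$ has rank invertible in $R'$. The normalized trace on that summand is a retraction $A'\to R'$, so $A'$ is admissible. In case (1), $R'$ satisfies $(\mathrm Q)$ by Lemma \ref{kleinian}. By Theorem \ref{algebras}, only finitely many algebras $A'$ arise from modules of rank $r$.

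Fix $M$, and consider the reflexive $R$-modules $N$ with $\End_{R'}(N')\cong A'$. Then $L_N=\Hom_{A'}(M',N')$ is reflexive of rank one, and $N'\cong(M'\otimes L_N)^{**}$, as one checks in codimension $1$. Comparing determinants, we see that the class of $L_N$ in the cokernel of $\Cl(R)\to\Cl(R')$ is killed by $r$. So this class takes finitely many values. If $N_1$ and $N_2$ give the same value, then $N_1$ and $(N_2\otimes L)^{**}$ become isomorphic over $R'$ for some $L\in\Cl(R)$. Isomorphism of finite modules descends along flat local homomorphisms (\cite[Chapter 2]{LW}), so $N_1$ is a twist of $N_2$.
\end{proof}

For MCM modules there is no need to twist.

\begin{cor}
Let $R$ be as in Theorem \ref{algebras}, and Gorenstein. Then there are only finitely many MCM modules $N$ of each rank such that $\End_R(N)$ is MCM.
\end{cor}

\begin{proof}
The algebra $\End_R(R\oplus N)$ is admissible, and it determines $R\oplus N$ up to twisting. If the twist by $L$ has a free summand, then $L^*$ is a summand of $R\oplus N$. By the Krull--Schmidt theorem this leaves finitely many choices of $L$.
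\end{proof}

Modules with $\Ext^1(M,M)=0$ over the completion of a graded ring are known to be gradable (\cite{KMV}). For NCCRs that hypothesis can be dropped.

\begin{cor}\label{graded}
Let $R$ be a finitely generated $\mathbb Z^m$-graded Gorenstein normal domain over an algebraically closed field $k$ of characteristic zero. Assume that some homomorphism $\mathbb Z^m\to\mathbb Z$ makes $R$ positively graded with $R_0=k$, and let $\widehat R$ be the completion at the irrelevant ideal $\fn$. Then every module giving an NCCR of $\widehat R$ is the completion of a $\mathbb Z^m$-graded $R$-module.
\end{cor}

\begin{proof}
Let $M$ be such a module, of rank $r$. The torus $\mathbb T=(k^\times)^m$ acts on $\widehat R$. It is divisible, so it acts trivially on any finite set and on the finitely generated group $\Cl(\widehat R)$. By Theorem \ref{main}, each translate of $M$ is a twist of $M$ by some $L$, and determinants show that $L$ is $r$-torsion. So the orbit of $M$ is finite. It follows that $\mathbb T$ fixes the isomorphism class of each indecomposable summand $N$ of $M$.

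Let $H_n$ be the algebraic group of pairs $(t,\varphi)$, where $t\in\mathbb T$ and $\varphi$ is a $t$-semilinear automorphism of $N/\fn^nN$. Replace these groups by their stable images. They then map onto $\mathbb T$, and the transition maps are surjective with unipotent kernels. A compatible choice of maximal tori gives a torus $\widetilde{\mathbb T}$ which acts on $N$ and maps onto $\mathbb T$. Its kernel is the group of scalars, since $\End(N)$ is local. So the surjection splits, and $\mathbb T$ acts on $N$. Choose generators and relations of $N$ which are eigenvectors. The resulting presentation matrix has homogeneous entries, and these lie in $R$ by positivity.
\end{proof}

Finally, we show that the hypotheses are needed. In these examples $k=\mathbb C$.

\begin{eg}
Over $k[[x,y,u,v]]/(xy-uv)$, let $I=(x,u)$. The modules $I^{(n)}\oplus I^{(n+1)}$ all give NCCRs, so twisting must be allowed in Theorem \ref{main}. The third Veronese subring of $k[[x,y,z]]$ has finite class group, and infinitely many modules with three indecomposable summands give NCCRs of it (\cite{IY}). So the rank cannot be replaced by the number of summands.
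\end{eg}

\begin{eg}
Non-crepant resolutions can move in families. Let $R=k[[x,y,z]]$, let $I$ be an ideal of colength $2$, and let $M_I$ be the direct sum of $R$ and the second syzygy of $k\oplus R/I$. This is a reflexive module of rank $5$. Since $\End_R(k\oplus R/I)$ has finite global dimension, so does $\End_R(M_I)$, by \cite{DIITWY}. The annihilator of $\Ext^1_R(M_I,R)$ is $I$, and $\Cl(R)=0$. So these $R$-algebras are pairwise non-isomorphic.
\end{eg}

\begin{eg}
Theorem \ref{algebras} needs some condition in codimension $2$. If $R$ is the completed cone over a smooth plane cubic, then $\Cl(R)$ is uncountable. The algebras $\End_R(R\oplus L)$ are all admissible, and each determines $L\in\Cl(R)$ up to inversion.
\end{eg}

\begin{thebibliography}{DIITWY}

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

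\bibitem[Br]{Br} A. Braun, \emph{On Artin's theorem and Azumaya algebras}, J. Algebra 77 (1982).

\bibitem[Da]{Da} H. Dao, \emph{Remarks on non-commutative crepant resolutions of complete intersections}, Adv. Math. 224 (2010).

\bibitem[DIITWY]{DIITWY} H. Dao, O. Iyama, S. Iyengar, R. Takahashi, M. Wemyss, Y. Yoshino, \emph{Noncommutative resolutions using syzygies}, Bull. Lond. Math. Soc. 51 (2019).

\bibitem[DITV]{DITV} H. Dao, O. Iyama, R. Takahashi, C. Vial, \emph{Non-commutative resolutions and Grothendieck groups}, J. Noncommut. Geom. 9 (2015).

\bibitem[DS]{DS} H. Dao, I. Shipman, \emph{Representation schemes and rigid maximal Cohen--Macaulay modules}, Selecta Math. 23 (2017).

\bibitem[Eis]{Eis} F. Eisele, \emph{On the geometry of lattices and finiteness of Picard groups}, J. Reine Angew. Math. 782 (2022).

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Adic approximations of complexes, and multiplicities}, Nagoya Math. J. 54 (1974).

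\bibitem[IY]{IY} O. Iyama, Y. Yoshino, \emph{Mutation in triangulated categories and rigid Cohen--Macaulay modules}, Invent. Math. 172 (2008).

\bibitem[KMV]{KMV} B. Keller, D. Murfet, M. Van den Bergh, \emph{On two examples by Iyama and Yoshino}, Compos. Math. 147 (2011).

\bibitem[LW]{LW} G. Leuschke, R. Wiegand, \emph{Cohen--Macaulay representations}, Math. Surveys Monogr. 181, Amer. Math. Soc., 2012.

\bibitem[NV]{NV} A. Nordskova, M. Van den Bergh, \emph{NCCRs of cones over del Pezzo surfaces}, arXiv:2604.11319.

\bibitem[V1]{V1} M. Van den Bergh, \emph{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem[V2]{V2} M. Van den Bergh, \emph{Non-commutative crepant resolutions, an overview}, arXiv:2207.09703.

\bibitem[We]{We} M. Wemyss, \emph{Flops and clusters in the homological minimal model programme}, Invent. Math. 211 (2018).

\end{thebibliography}

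\end{document}
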